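\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\caC}{{\mathcal C}}
\newcommand{\cS}{{\mathbb S}}
\newcommand{\cQ}{{\mathbb Q}}
\newcommand{\cF}{{\mathbb F}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\uhom}{\underline{\mathrm{Hom}}}
\newcommand{\colim}{\mathrm{colim}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\Free}{\mathrm{Free}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defi}{Definition}
\newtheorem{ex}{Example}
\newtheorem{rem}{Remark}

\begin{document}

\title{Finitely presented localizations of the sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Zariski open subschemes of the sphere spectrum in the
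sense of To\"en and Vezzosi. A smashing localization of the sphere is
finitely presented as an $E_\infty$-ring if and only if it is the
localization away from one finite spectrum. In particular the
$E(n)$-local sphere is not finitely presented over the $p$-local sphere
for $n\ge 2$. In a first part we show, over any commutative ring spectrum,
that finite presentation of an idempotent algebra is the same condition for
all operads $E_n$, $1\le n\le\infty$. In a second part we show that such
algebras are detected by complex cobordism, and deduce the classification.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Algebraic geometry over ring spectra is by now a standard tool, and for
connective rings its topologies are usually taken from the ring of
components. To\"en and Vezzosi proposed a definition which makes no reference
to homotopy groups (\cite{tv-bn}, \cite{tv-hag}). They call a map $R\to A$ of
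$E_\infty$-rings a Zariski open immersion if $A\otimes_RA\to A$ is an
equivalence and $A$ is finitely presented, i.e.\ compact, as an
$E_\infty$-$R$-algebra. The first condition says that $A$ is a smashing
localization of $R$. The basic examples are the localizations away from a
perfect module. For the sphere spectrum $\cS$ these are finite localizations
in the sense of \cite{mil-fin}, so this topology sees the chromatic
filtration.

At about the same time Balmer attached a space to every tensor triangulated
category (\cite{bal}). For the perfect $R$-modules its quasi-compact open
subsets correspond precisely to the examples just mentioned. So one would like
to know whether there are further Zariski open immersions, first of all for
the sphere, which is the base of the whole theory.

Over an ordinary noetherian ring there are none, since there every smashing
localization is finite (\cite{nee}). Over connective rings Bhatt and
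Halpern-Leistner identified the finitely presented localizations which are
bounded below (\cite{bhl}), but this hypothesis excludes the chromatic ones.
For the sphere the telescope conjecture of \cite{rav-loc} would have given the
answer. That conjecture is false at all heights $n\ge2$ by \cite{bhls}, so the
$E(n)$-local spheres $L_n\cS$ are smashing localizations which are not finite,
and no classification of all smashing localizations is available. As far as we
know it has remained open which of them are finitely presented. The aim of
this paper is to settle this: only the localizations away from a finite
spectrum are. Hence the Zariski site of the sphere is that of its Balmer
spectrum, although the telescope conjecture fails.

The difficulty is that one relation imposed on an $E_\infty$-ring forces
infinitely many others, namely those obtained from it by power operations. So
in the first part we study algebras with one cell and remove the operad from
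the problem. We show that an idempotent algebra $A$ is finitely presented if
and only if there is a single map $\xi$ from a compact object to the unit such
that the $A$-modules are exactly the objects $M$ with $\xi\otimes M=0$
(Theorem \ref{main-alg}). The main step passes from $E_{n+1}$ to $E_n$ by means
of the center of a one-cell algebra, which we compute with a fibre sequence of
Francis and Lurie (\cite{fra}, \cite{ha}). Centers of quotient rings were
studied in \cite{bl} and \cite{ang}. The principle that passing to a power of
an ideal improves the commutativity of the quotient is known from the work of
Burklund (\cite{bur}).

In the second part we prove that a ring $B$ is local for a finitely presented
localization as soon as $B\otimes MU$ is (Theorem \ref{main-desc}). Here we
follow the route of the proof of the nilpotence theorem in \cite{dhs}, and we
use the Bousfield equivalences established there. The additional ingredient is
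a form of nilpotence in which the exponent is always $2$. The classification
(Theorem \ref{main-sphere}) then follows from the known validity of the
telescope conjecture for $MU$.

Theorems \ref{main-alg} and \ref{main-desc} hold over every $E_\infty$-ring.
The classification itself we obtain for the sphere and its localizations at
primes. We do not decide it over an arbitrary $E_\infty$-ring.

\section{Preliminaries}

We use $\infty$-categories as in \cite{ha}. Throughout, $\caC$ is a compactly
generated stable symmetric monoidal $\infty$-category whose tensor product
preserves colimits in each variable and whose compact objects are exactly the
dualizable ones. The example to keep in mind is the category of modules over an
$E_\infty$-ring. We write $\one$ for the unit and $\uhom$ for the internal Hom.
An equation between maps means that they are homotopic, and an object also
denotes its identity map.

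For $1\le n\le\infty$ let $\Alg_n$ be the category of $E_n$-algebras in $\caC$.
Sifted colimits in $\Alg_n$ are computed in $\caC$
(\cite[Proposition 3.2.3.1]{ha}). A \emph{pointed} object is an object $B$ with
a map $\eta_B:\one\to B$. We call it \emph{unital} if there is a map
$B\otimes B\to B$ for which $\eta_B$ is a two-sided unit up to homotopy.

Let $\xi:W\to\one$ be a map. We say that $\xi$ \emph{kills} an object $M$ if
$\xi\otimes M=0$, and that $\xi$ \emph{vanishes in} a pointed object $B$ if
$\eta_B\xi=0$. If $\xi$ kills $M$, then it kills every $Y\otimes M$, and every
map to $\one$ which factors through $\xi$ kills $M$.

\begin{lem} \label{kill}
\begin{enumerate}
\item A map $\xi$ vanishes in a unital object $B$ if and only if it kills $B$.
\item If $M'\to M\to M''$ is a fibre sequence and $\xi$ kills $M'$ and $M''$,
then $\xi\otimes\xi$ kills $M$.
\end{enumerate}
\end{lem}
\begin{proof}
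The map $\xi\otimes B$ is $(\eta_B\xi)\otimes B$ followed by the
multiplication, and $\eta_B\xi=(\xi\otimes B)(W\otimes\eta_B)$. This gives (1).
In (2) the map $\xi\otimes M$ becomes zero in $M''$, so it has the form $ih$
with $h:W\otimes M\to M'$ and $i:M'\to M$. Hence
$$\xi\otimes\xi\otimes M=(\xi\otimes M)(W\otimes i)(W\otimes h)
=i\,(\xi\otimes M')(W\otimes h)=0\;.\qedhere$$
\end{proof}

An \emph{idempotent algebra} is a pointed object $A$ such that
$A\otimes\eta_A:A\to A\otimes A$ is an equivalence. It has a unique
$E_\infty$-structure with unit $\eta_A$, and $A\otimes-$ is a symmetric monoidal
localization of $\caC$ (\cite[Section 4.8.2]{ha}). Let
$$I\overset{\iota}{\longrightarrow}\one\longrightarrow A$$
be the fibre sequence. Then $A\otimes I=0$, so $I\otimes\iota$ is an
equivalence. We call $M$ \emph{$A$-local}, or just \emph{local}, if
$I\otimes M=0$. Local objects are closed under retracts and under tensoring
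with arbitrary objects. If $\uhom(I,M)=0$, then $M\simeq\uhom(A,M)$ is an
$A$-module and therefore local.

\begin{lem} \label{local}
Let $A$ be an idempotent algebra.
\begin{enumerate}
\item An object killed by $\iota$ is local.
\item If $B\to B'$ is a pointed map, $B$ is local and $B'$ is unital, then $B'$
is local.
\item For $B\in\Alg_n$ the space $\Map_{\Alg_n}(A,B)$ is contractible if $B$ is
local and empty otherwise.
\end{enumerate}
\end{lem}
\begin{proof}
In (1) the equivalence $I\otimes\iota\otimes M$ is zero. In (2) $B'$ is a
retract of $B\otimes B'$. This also gives the second case of (3). The first
case holds because $A$, being the localization of the initial algebra, is
initial among local algebras.
\end{proof}

In particular two idempotent algebras are equivalent if each is local for the
other.

\begin{defi}
An idempotent algebra $A$ is \emph{finitely presented} if it is a compact
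object of $\Alg_\infty$. A \emph{relation} of $A$ is a map $\xi:W\to\one$ with
$W$ compact which factors through $\iota$.
\end{defi}

A relation kills every local object. Write $I=\colim_\alpha W_\alpha$ as a
filtered colimit of compact objects. Then $\iota$ is the colimit of relations
$\xi_\alpha:W_\alpha\to\one$. The following observation will be used twice.

\begin{lem} \label{root}
Every relation $\xi$ factors through $\zeta\otimes\zeta$ for some relation
$\zeta$.
\end{lem}
\begin{proof}
Since $I\otimes\iota$ is an equivalence, $\xi$ factors through
$\iota\otimes\iota=\colim_\alpha(\xi_\alpha\otimes\xi_\alpha)$. Its domain is
compact, so it factors through some $\xi_\alpha\otimes\xi_\alpha$.
\end{proof}

For a compact object $K$ there is an idempotent algebra $L_K$ whose local
objects are the $M$ with $K\otimes M=0$. It is the \emph{localization away from
$K$}. A compact object $K'$ satisfies $K'\otimes L_K=0$ if and only if it lies
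in the thick tensor ideal generated by $K$ (\cite{mil-fin},
\cite[Section 3.3]{hps}).

\section{Cell algebras}

Let $A$ be an idempotent algebra in $\caC$. This section is devoted to the
following result.

\begin{thm} \label{main-alg}
Let $1\le n\le\infty$. Then $A$ is compact in $\Alg_n$ if and only if there is a
relation $\xi$ of $A$ such that every object killed by $\xi$ is local. In
particular compactness of $A$ in $\Alg_n$ does not depend on $n$.
\end{thm}

\begin{ex} \label{finite}
For $A=L_K$ one can take the evaluation $\xi:K^\vee\otimes K\to\one$. Indeed
$K\otimes\xi$ is split surjective, so $\xi\otimes M=0$ implies $K\otimes M=0$.
This recovers the fact that $L_K$ is finitely presented (\cite{tv-bn},
\cite{tv-hag}).
\end{ex}

For the proof we need algebras with one cell. For a map $\xi:W\to\one$ let $X$
be its cofibre, a pointed object, and let $P_n(\xi)$ be the free $E_n$-algebra
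on this pointed object. So
$$\Map_{\Alg_n}(P_n(\xi),B)\simeq\Map_{\one/}(X,B)$$
is the space of null-homotopies of $\eta_B\xi$. Equivalently, $P_n(\xi)$ is the
pushout of the two maps from the free $E_n$-algebra on $W$ to $\one$ given by
$\xi$ and by $0$. The construction preserves filtered colimits in $\xi$. For
$n\le m$ there are natural $E_n$-maps $P_n(\xi)\to P_m(\xi)$ under $X$.

\begin{lem} \label{stab}
The map $\colim_{n<\infty}P_n(\xi)\to P_\infty(\xi)$ is an equivalence of
pointed objects.
\end{lem}
\begin{proof}
Both sides preserve sifted colimits as functors of the pointed object $X$.
Every pointed object is a geometric realization of objects of the form
$\one\oplus Y$, so we may assume $X=\one\oplus Y$. Then the $n$-th term is
$\bigoplus_{k\ge0}(E_n(k)\otimes Y^{\otimes k})_{h\Sigma_k}$, and
$\colim_nE_n(k)\simeq E_\infty(k)$.
\end{proof}

\begin{defi}
A relation $\xi$ of $A$ is \emph{$n$-defining} if every $E_n$-algebra in which
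$\xi$ vanishes is local.
\end{defi}

By Lemma \ref{local}(2) this is equivalent to $P_n(\xi)$ being local.

\begin{lem} \label{compact}
$A$ is compact in $\Alg_n$ if and only if it has an $n$-defining relation.
\end{lem}
\begin{proof}
The algebra $P_n(\iota)=\colim_\alpha P_n(\xi_\alpha)$ is local by Lemmas
\ref{kill}(1) and \ref{local}(1), so it receives a map from $A$. If $A$ is
compact, this map factors through some $P_n(\xi_\alpha)$, which is then local.

Conversely let $\xi$ be $n$-defining and let $B=\colim B_i$ be a filtered
colimit in $\Alg_n$. If $B$ is not local, then no $B_i$ is. If $B$ is local,
then $\xi$ vanishes in $B$, hence in some $B_i$. So this $B_i$ and all later
ones are local. In both cases Lemma \ref{local}(3) shows that
$\colim\Map(A,B_i)\to\Map(A,B)$ is an equivalence.
\end{proof}

\begin{prop} \label{infty-n}
An $\infty$-defining relation is $n$-defining for some finite $n$.
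\end{prop}
\begin{proof}
Let $\xi$ be $\infty$-defining, let $X$ be its cofibre and write
$P_n=P_n(\xi)$. Denote by $i_1,i_2:P_n\to P_n\otimes P_n$ the two canonical
$E_n$-maps. Since $P_\infty$ is local there is an algebra map
$a:A\to P_\infty$, and since $\xi$ is a relation there is a pointed map
$f:X\to A$. Set $g_\infty=af$, and let $e_\infty$ be the algebra endomorphism of
$P_\infty$ which extends $g_\infty$. Lemma \ref{local}(3) gives $e_\infty a=a$
and $i_1a=i_2a$ as algebra maps. Therefore
\begin{equation} \label{two-eq}
e_ng_n=g_n\qquad\text{and}\qquad i_1g_n=i_2g_n
\end{equation}
hold as pointed maps for $n=\infty$.

The pointed object $X$ is compact. So by Lemma \ref{stab} the map $g_\infty$
lifts to compatible pointed maps $g_n:X\to P_n$ for all large $n$. Let $e_n$ be
the $E_n$-endomorphism of $P_n$ extending $g_n$. The $e_n$ commute with the
transition maps, as one checks on $X$. We have $P_\infty=\colim P_n$ and
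$P_\infty\otimes P_\infty=\colim P_n\otimes P_n$, so by compactness again
(\ref{two-eq}) holds for some finite $n$. Fix it and write $P=P_n$, $e=e_n$. By
the universal property of $P$ we get
$$e^2=e\qquad\text{and}\qquad i_1e=i_2e\;.$$

Idempotents split in the homotopy category of $\caC$ (\cite{bn}). So there are
maps $r:P\to Q$ and $s:Q\to P$ in $\caC$ with $sr=e$ and $rs=\id$. Put
$\eta=r\eta_P$ and $\mu=r\mu_P(s\otimes s)$, where $\mu_P$ is the multiplication
of $P$. Then $s\eta=e\eta_P=\eta_P$, so $s$ is pointed and $\eta$ is a two-sided
unit for $\mu$. From $s=es$ we obtain
$$Q\otimes\eta=(r\otimes r)\,i_1es=(r\otimes r)\,i_2es=\eta\otimes Q\;.$$
It follows that
$$(Q\otimes\eta)\mu=(\mu\otimes Q)(Q\otimes Q\otimes\eta)
=(\mu\otimes Q)(Q\otimes\eta\otimes Q)=\id\;.$$
Also $\mu(Q\otimes\eta)=\id$. Hence $(Q,\eta)$ is an idempotent algebra, and in
particular it underlies an $E_\infty$-algebra. The relation $\xi$ vanishes in
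$P$ and therefore in $Q$. As $\xi$ is $\infty$-defining, $Q$ is $A$-local. By
Lemma \ref{local}(2), applied to $s$, so is $P$.
\end{proof}

To lower $n$ we use centers. Let $1\le n<\infty$ and $T\in\Alg_n$. The category
of $E_n$-modules over $T$ is stable and tensored over $\caC$. We write
$\uhom_T$ for its $\caC$-valued Hom and $\Free$ for the free module functor, so
that $\uhom_T(\Free(Y),N)\simeq\uhom(Y,N)$. We need two known facts.

\begin{itemize}
\item The object $Z(T)=\uhom_T(T,T)$ underlies an $E_{n+1}$-algebra, the center
of $T$, and there is a map of $E_n$-algebras $Z(T)\to T$
(\cite[Section 5.3.1]{ha}).
\item Let $\mathbb L_T$ be the cotangent complex, i.e.\ the module for which
$\Map(\mathbb L_T,N)$ is the space of $E_n$-sections of the trivial square zero
extension $T\oplus N\to T$. Then there is a fibre sequence of modules
$$\Free(\one)\longrightarrow T\longrightarrow\Sigma^n\mathbb L_T$$
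(\cite{fra}, \cite[Theorem 7.3.5.1]{ha}).
\end{itemize}

\begin{prop} \label{center}
Let $1\le n<\infty$ and let $\zeta:W\to\one$ be a map with $W$ compact. Then
$\zeta\otimes\zeta$ kills the center of $P_n(\zeta)$.
\end{prop}
\begin{proof}
Let $T=P_n(\zeta)$ and let $X$ be the cofibre of $\zeta$. A section of
$T\oplus N\to T$ is the same as a pointed lift of $X\to T$, i.e.\ a map from
$X/\one\simeq\Sigma W$ to $N$. Thus $\mathbb L_T\simeq\Free(\Sigma W)$. Applying
$\uhom_T(-,T)$ to the sequence above we get a fibre sequence
$$\Sigma^{-n-1}W^\vee\otimes T\longrightarrow Z(T)\longrightarrow T$$
in $\caC$. The outer terms are killed by $\zeta$, because $\zeta$ vanishes in
$T$. Now use Lemma \ref{kill}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-alg}]
A relation as in the statement is $n$-defining for all $n$ by Lemma
\ref{kill}(1). So one direction follows from Lemma \ref{compact}.

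Let $A$ be compact in $\Alg_n$. By Lemma \ref{compact} and Proposition
\ref{infty-n} it has an $m$-defining relation $\xi$ for some finite $m$. Suppose
$m\ge2$. Choose a relation $\zeta$ as in Lemma \ref{root} and let
$T=P_{m-1}(\zeta)$. By Proposition \ref{center} the map $\xi$ vanishes in the
$E_m$-algebra $Z(T)$, which is therefore local. Since $Z(T)$ maps to $T$, the
algebra $T$ is local. So $\zeta$ is $(m-1)$-defining.

By induction there is a $1$-defining relation $\xi$. Let $M$ be killed by $\xi$.
By adjunction $\xi$ vanishes in the $E_1$-algebra $\uhom(M,M)$, so this algebra
is local. Then $M$ is local, being a retract of $\uhom(M,M)\otimes M$.
\end{proof}

\section{Descent} \label{descent}

The category of spectra acts on $\caC$, and we denote this action by $\otimes$
as well. Our second result is

\begin{thm} \label{main-desc}
Let $A$ be a finitely presented idempotent algebra in $\caC$ and let $B$ be an
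$E_1$-algebra in $\caC$. If $B\otimes MU$ is $A$-local, then so is $B$.
\end{thm}

By a \emph{filtered ring spectrum} we mean an $E_1$-algebra for the Day
convolution in sequences $F_0\to F_1\to\cdots$ of spectra. We set $F_m=0$ for
$m<0$, $F_\infty=\colim F_m$ and $\gr_mF=F_m/F_{m-1}$. Fix a prime $p$.

\begin{defi}
A filtered ring spectrum $F$ with $p$-local terms is \emph{of polynomial type}
if
\begin{enumerate}
\item $\pi_*\gr F=(\pi_*F_0)[y]$ for a central element $y\in\pi_*\gr_1F$ of even
degree, and
\item the groups $\pi_iF_0$ are torsion for odd $i$.
\end{enumerate}
\end{defi}

We recall the filtrations of \cite{dhs}. Let $X(k)$ be the Thom spectrum of
$\Omega SU(k)\to\Omega SU\simeq BU$. These are ring spectra with $X(1)=\cS$ and
$\colim X(k)=MU$. Filter $\Omega S^{2k+1}$ by the stages $J_m$ of the James
construction on $S^{2k}$. Let $F^{(k)}_m$ be the $p$-localized Thom spectrum of
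the pullback of $\Omega SU(k+1)\to\Omega S^{2k+1}$ to $J_m$. Then
$F^{(k)}_0=X(k)_{(p)}$ and $F^{(k)}_\infty=X(k+1)_{(p)}$. Step III of \cite{dhs}
(see also \cite[Chapter 9]{rav-book}) states that for all $j\ge0$ and every
spectrum $Y$
\begin{equation} \label{step3}
Y\otimes F^{(k)}_{p^j-1}=0\quad\Longleftrightarrow\quad Y\otimes X(k)_{(p)}=0\;.
\end{equation}
The same holds for $Y\in\caC$, as one sees by taking mapping spectra out of
compact objects.

\begin{prop} \label{poly}
$F^{(k)}$ is a filtered ring spectrum of polynomial type.
\end{prop}

\begin{prop} \label{square}
Let $F$ be of polynomial type and let $B$ be an $E_1$-algebra in $\caC$. Let
$\zeta:W\to\one$ be a map with $W$ compact which vanishes in
$B\otimes F_\infty$. Then $\zeta\otimes\zeta$ kills $B\otimes F_{p^j-1}$ for
some $j$.
\end{prop}

Both Propositions are proved in section \ref{proofs}. What matters in the
second one is that the exponent $2$ does not depend on $\zeta$. This allows us
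to combine it with Lemma \ref{root}.

\begin{proof}[Proof of Theorem \ref{main-desc}]
An object is local if its localizations at all primes are. So we may replace $B$
by $B\otimes\cS_{(p)}$. Let $\xi$ be a relation as in Theorem \ref{main-alg},
and let $\zeta$ be a relation such that $\xi$ factors through
$\zeta\otimes\zeta$.

The relation $\xi$ vanishes in $B\otimes MU=\colim_k B\otimes X(k)$, hence in
some $B\otimes X(k)$. This algebra is then local. As $X(1)=\cS$, it remains to
show that $B\otimes X(k)$ is local whenever $B\otimes X(k+1)$ is.

In that case the relation $\zeta$ vanishes in
$B\otimes X(k+1)=B\otimes F^{(k)}_\infty$. By Propositions \ref{poly} and
\ref{square} there is a $j$ such that $\zeta\otimes\zeta$, and hence $\xi$, kills
$B\otimes F^{(k)}_{p^j-1}$. So this object is local, i.e.\
$I\otimes B\otimes F^{(k)}_{p^j-1}=0$. Now (\ref{step3}) gives
$I\otimes B\otimes X(k)=0$.
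\end{proof}

\begin{rem}
The spectra $F^{(k)}_{p^j-1}$ come with no multiplication. This is why we need
the full strength of Theorem \ref{main-alg}, which concerns arbitrary objects
and not only algebras.
\end{rem}

\begin{cor}
Let $A$ and $A'$ be finitely presented idempotent algebras in $\caC$. If
$A\otimes MU\simeq A'\otimes MU$ in $\caC$, then $A\simeq A'$ as algebras.
\end{cor}
\begin{proof}
By Theorem \ref{main-desc} each of $A$ and $A'$ is local for the other.
\end{proof}

\section{The sphere spectrum}

Let $p$ be a prime. For $0\le i\le\infty$ let $K(i)$ be the Morava $K$-theory,
with $K(0)=H\cQ$ and $K(\infty)=H\cF_p$. For finite $n\ge0$ let $L_n$ be the
Bousfield localization with respect to $K(0)\oplus\cdots\oplus K(n)$, i.e.\ the
$E(n)$-localization. Let $L_n^f\cS$ be the localization of $\cS_{(p)}$ away from
a finite spectrum of type $n+1$. Both $L_n^f\cS$ and $L_n\cS$ are idempotent
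algebras, the latter by the smash product theorem (\cite{rav-book}).

\begin{thm} \label{main-sphere}
\begin{enumerate}
\item The finitely presented idempotent algebras over $\cS_{(p)}$ are $0$,
$\cS_{(p)}$ and the $L^f_n\cS$, $n\ge0$.
\item The finitely presented idempotent algebras over $\cS$ are the
localizations $L_K$ away from a finite spectrum $K$.
\end{enumerate}
\end{thm}

We use the following facts from chromatic homotopy theory.

\begin{itemize}
\item A $p$-local ring spectrum whose $K(i)$-homology vanishes for all
$0\le i\le\infty$ is zero (\cite{hs}).
\item $\cS_{(p)}$ is harmonic, i.e.\ Bousfield local for
$\bigoplus_{i<\infty}K(i)$ (\cite{rav-loc}).
\item $L^f_n\cS\otimes BP\simeq L_nBP$ (\cite[Section 1]{hov}). Since $MU_{(p)}$
is a sum of shifts of $BP$, it follows that $L_n^f\cS\otimes MU$ is
$E(n)$-local.
\end{itemize}

The next Lemma is well known. We include the argument.

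\begin{lem} \label{between}
Let $A$ be an idempotent algebra over $\cS_{(p)}$ different from $0$ and
$\cS_{(p)}$. Then there is a finite $n\ge0$ such that $A$ is $L_n^f\cS$-local and
every $E(n)$-local spectrum is $A$-local.
\end{lem}
\begin{proof}
As $I\otimes A=0$, the K\"unneth formula shows that for each $i$ exactly one of
$K(i)_*I$ and $K(i)_*A$ vanishes. Let $D$ be the set of $0\le i\le\infty$ with
$K(i)_*I=0$.

If $i\in D$, then $\uhom(I,Y)=0$ for every Bousfield $K(i)$-local $Y$, and so
$I\otimes Y=0$. For $0<i<\infty$ take for $Y$ a Morava $E$-theory of height $i$,
and for $i=\infty$ the $p$-complete sphere. Then $K(j)_*Y\ne0$ for all $j\le i$,
so $j\in D$ by the K\"unneth formula. Hence $D$ is an initial segment.

If $D$ contains all finite $i$, then $\uhom(I,\cS_{(p)})=0$ and
$A\simeq\cS_{(p)}$. If $D$ is empty, then $A=0$ by the first fact above. So
$D=\{0,\ldots,n\}$ for a finite $n$. Then $\uhom(I,Y)=0$ for all $E(n)$-local
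$Y$, which is the second claim. Let $V$ be finite of type $n+1$. The ring
spectrum $A\otimes V\otimes V^\vee$ has no $K(i)$-homology for any
$0\le i\le\infty$, so it is zero. Therefore its module $A\otimes V$ is zero,
which is the first claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-sphere}]
All the listed algebras are finitely presented by Example \ref{finite}.

Let $A$ be finitely presented over $\cS_{(p)}$ and different from $0$ and
$\cS_{(p)}$. Let $n$ be as in Lemma \ref{between}. The spectrum
$L_n^f\cS\otimes MU$ is $E(n)$-local and hence $A$-local. By Theorem
\ref{main-desc} the algebra $L_n^f\cS$ is $A$-local. Since $A$ is also
$L_n^f\cS$-local, we get $A\simeq L_n^f\cS$. This proves (1).

Now let $A$ be finitely presented over $\cS$, and let $\xi:W\to\cS$ be a relation
as in Theorem \ref{main-alg}. Its $p$-localization is such a relation for
$A_{(p)}$, so (1) applies to every $A_{(p)}$. If $A\otimes H\cQ=0$, it follows
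that all $A_{(p)}$ vanish, and $A=0=L_\cS$.

Otherwise $I\otimes H\cQ=0$, so $I\simeq\bigoplus_pI_{(p)}$ and no $A_{(p)}$
vanishes. Let $\Pi$ be the set of primes with $I_{(p)}\ne0$. For $p\in\Pi$ we
have $A_{(p)}\simeq L^f_{n(p)}\cS$ with $n(p)\ge0$. Choose a $p$-power torsion
finite spectrum $V_p$ of type $n(p)+1$. Then a spectrum $M$ is $A$-local if and
only if $V_p\otimes M=0$ for all $p\in\Pi$.

Since $W$ is compact, $\xi$ factors through the sum of finitely many $I_{(p)}$.
For every other prime $\ell$ it kills the Moore spectrum $\cS/\ell$, which is
therefore local. This forces $\ell\notin\Pi$, because otherwise
$V_\ell\otimes\cS/\ell\ne0$. So $\Pi$ is finite and $A\simeq L_K$ with
$K=\bigoplus_{p\in\Pi}V_p$.
\end{proof}

\begin{cor}
The $E(n)$-local sphere $L_n\cS$ is finitely presented over $\cS_{(p)}$ if and
only if $n\le1$. For $n\ge2$ it is not compact as an $E_m$-algebra over
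$\cS_{(p)}$ for any $1\le m\le\infty$.
\end{cor}
\begin{proof}
By Theorems \ref{main-alg} and \ref{main-sphere} and a comparison of Morava
$K$-homologies, compactness is equivalent to $L_n\cS\simeq L_n^f\cS$. This is
clear for $n=0$, holds for $n=1$ by \cite{mah} and \cite{mil-adams}, and fails
for all $n\ge2$ and all $p$ by \cite{bhls}.
\end{proof}

The small Zariski site of $\cS$ has as objects the finitely presented idempotent
algebras. A family of maps $A\to A_i$ is a covering if base change along some
finite subfamily is jointly conservative on $A$-modules (\cite{tv-bn}).

\begin{cor}
The small Zariski site of the sphere spectrum is equivalent to the site of
quasi-compact open subsets of the Balmer spectrum of finite spectra.
\end{cor}
\begin{proof}
By \cite{bal} the quasi-compact open subsets are the complements $U(K)$ of the
supports of finite spectra $K$. Moreover $\supp\,K'\subset\supp\,K$ if and only
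if $K'$ lies in the thick tensor ideal generated by $K$, i.e.\ if and only if
$L_K$ is $L_{K'}$-local. So by Theorem \ref{main-sphere} the assignment
$L_K\mapsto U(K)$ identifies the two partially ordered sets.

Consider finitely many maps $L_K\to L_{K_i}$, and let $I_i$ be the fibre of
$\cS\to L_{K_i}$. The $L_K$-modules which vanish after all these base changes
are the objects of the form $M\otimes L_K\otimes\bigotimes_iI_i$. They are all
zero if and only if $L_K\otimes\bigotimes_iK_i=0$. This means
$\bigcap_i\supp\,K_i\subset\supp\,K$, i.e.\ that the $U(K_i)$ cover $U(K)$.
\end{proof}

\section{Proofs} \label{proofs}

It remains to establish the two Propositions of section \ref{descent}.

\begin{proof}[Proof of Proposition \ref{poly}]
Let $H=\Omega S^{2k+1}$ and $R=X(k)_{(p)}$. For $h\in H$ let $\Phi(h)$ be the
$p$-localized Thom spectrum of the fibre of $\Omega SU(k+1)\to H$ over $h$. The
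maps from $\Omega SU(k+1)$ to $H$ and to $BU$ are loop maps. So $\Phi$ is a lax
monoidal functor from $H$ to spectra with $\Phi(1)=R$. It therefore lifts to a
lax monoidal functor to $R$-bimodules. As $H$ is connected, every $\Phi(h)$ is
equivalent to the bimodule $R$, and the maps
$\Phi(h)\otimes_R\Phi(h')\to\Phi(hh')$ are equivalences.

We have $F^{(k)}_m=\colim_{J_m}\Phi$. The James filtration is multiplicative, so
$F=F^{(k)}$ is a filtered ring spectrum. The space $J_m$ arises from $J_{m-1}$
by attaching one cell of dimension $2km$, over which $\Phi$ is constant. Hence
$\gr_mF\simeq\Sigma^{2km}R$ as an $R$-bimodule. The product of the $a$-th and
the $b$-th cell is the $(a+b)$-th cell, so
$\gr_aF\otimes_R\gr_bF\to\gr_{a+b}F$ is an equivalence.

Let $y\in\pi_{2k}\gr_1F$ correspond to $1\in\pi_0R$ under such an equivalence of
bimodules. Then $y$ commutes with $\pi_*R$, and $y^m$ freely generates
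$\pi_*\gr_mF$. This is condition (1). Condition (2) holds since
$\pi_*R\otimes\cQ\cong H_*(\Omega SU(k);\cQ)$ is concentrated in even degrees.
\end{proof}

For the other Proposition we need a splitting of the kind known from James
periodicity. Its first step is the familiar observation, used for example in
\cite{hs}, that high $p$-th powers survive for a long time in a multiplicative
spectral sequence.

\begin{lem} \label{split}
Let $F$ be of polynomial type and $c\ge1$. Then there is a $j$ such that for
$m=p^j-1$ the boundary map
$$\partial:\;\Sigma^{-1}(F_{m+c}/F_m)\longrightarrow F_m$$
factors through $F_{m-c}\to F_m$.
\end{lem}
\begin{proof}
Consider the multiplicative spectral sequence of $F$, with $E^1=\pi_*\gr F$. An
element of $\pi_*\gr_qF$ is a cycle for $d^1,\ldots,d^{r-1}$ if and only if it
lifts to $\pi_*(F_q/F_{q-r})$. Suppose that $w=y^{p^i}$ is such a cycle. Its
class in $E^r$ is central and of even degree. The element $d^rw$ has odd degree,
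so it is annihilated by some $p^a$. Therefore
$$d^r(w^{p^a})=p^aw^{p^a-1}d^rw=0\;.$$
By induction on $r$ we find a power $q=p^j$ such that $y^q$ lifts to an element
$z\in\pi_d(F_q/F_{q-2c})$, where $d$ is the degree of $y^q$. Let $m=q-1$.Multiplication by $z$ gives maps
$$\Sigma^dF_i\longrightarrow F_{q+i}/F_{q+i-2c}\longrightarrow F_{q+i}/F_{q-1}
\;,\qquad -1\le i\le c-1\;,$$
which are natural in $i$. For $i=-1$ both ends are zero. On successive
quotients the compositions induce multiplication by $y^q$ from
$\Sigma^d\gr_iF$ to $\gr_{q+i}F$, which is an equivalence. So all the
compositions are equivalences. For $i=c-1$ this says that
$$F_{m+c}/F_{m-c}\longrightarrow F_{m+c}/F_m$$
has a section. Hence the associated boundary map is zero. That map is the
composition of $\partial$ with $F_m\to F_m/F_{m-c}$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{square}]
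Write $N_i=B\otimes F_i$. Since $W$ is compact, $\zeta$ vanishes in $N_c$ for
some $c\ge1$. Let $t_i:N_i\to N_{i+c}$ be the transition map. It is given by
multiplication with the unit $\one\to N_c$. So $\zeta\otimes t_i$ factors as
$$W\otimes N_i\longrightarrow N_c\otimes N_i\longrightarrow N_{i+c}\;,$$
where the first map is $(\eta_{N_c}\zeta)\otimes N_i$. Thus
\begin{equation} \label{shift}
\zeta\otimes t_i=0\qquad\text{for all }i\;.
\end{equation}

Choose $m=p^j-1$ as in Lemma \ref{split}. By (\ref{shift}) for $i=m$ the map
$\zeta\otimes N_m$ becomes zero in $N_{m+c}$, so it factors through
$B\otimes\partial$. By the Lemma it can then be written as $t_{m-c}h$ for a map
$h:W\otimes N_m\to N_{m-c}$. Using (\ref{shift}) for $i=m-c$ we conclude
$$\zeta\otimes\zeta\otimes N_m
=(\zeta\otimes N_m)(W\otimes t_{m-c})(W\otimes h)
=(\zeta\otimes t_{m-c})(W\otimes h)=0\;.\qedhere$$
\end{proof}

\end{document}
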